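\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\renewcommand{\L}{\mathcal L}\renewcommand{\S}{\mathcal S}\renewcommand{\O}{\mathcal O}
\newcommand{\T}{\mathcal T}\newcommand{\M}{\mathcal M}\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}\newcommand{\Q}{\mathbf Q}\newcommand{\z}{\mathsf z}
\newcommand{\ww}{\mathfrak w}\newcommand{\s}{\mathfrak s}\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} (#2)}

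\begin{document}

\title[The antiferromagnetic $XY$ model at low temperature]{The antiferromagnetic $XY$ model on the triangular lattice: Chirality and algebraic order at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the low-temperature phase of the antiferromagnetic $XY$ model on the two-dimensional triangular lattice. There are exactly two ergodic Gibbs measures, and they have opposite chiralities. In each of them the spin correlation is asymptotic to a power of the distance, modulated by the $120^\circ$ pattern of the ground states. We compute all correlations of well-separated spins and chiralities, and we identify the exponent in terms of the spin stiffness.
\end{abstract}

\maketitle

\section{Introduction}

In two dimensions, thermal fluctuations act very differently on discrete and on continuous symmetries. A discrete symmetry can be broken at low temperature. The rotational symmetry of planar spins cannot \cite{DS,Pfi}, but it may give rise to a Berezinskii--Kosterlitz--Thouless (BKT) phase, in which correlations decay like a power of the distance \cite{Ber,KT}. Villain observed that frustration can produce both kinds of degeneracy in one system \cite{Vil}. The standard example is the planar antiferromagnet on the triangular lattice $\L$, in which a spin field $u\colon\L\to\mathbb S^1\subset\mathbb C$ has the energy
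\begin{equation}\label{intro:energy}
\sum_{\{x,y\}:\,|x-y|=1}u(x)\cdot u(y)\,.
\end{equation}
Up to a rotation, its ground states are the two $120^\circ$ patterns $e^{\pm\iota\Q\cdot x}$, where $\Q=(-4\pi/3,0)$. They are told apart by the chirality $\chi$, which records the sense in which the spins turn from one sublattice to the next.

Bach, Cicalese, Kreutz, and Orlando analyzed the two basic excitations of \eqref{intro:energy} at zero temperature. A wall between the two chiralities costs an energy proportional to its length \cite{BCKO1}, and a vortex costs a logarithmically large energy \cite{BCKO2}. These are the energies that enter the arguments of Peierls and of Kosterlitz and Thouless. They support the prediction of Miyashita and Shiba \cite{MS} and of Lee, Joannopoulos, Negele, and Landau \cite{LJNL}: at low positive temperature, long-range order of the chirality should coexist with algebraic order of the spins. The large physical literature on the two resulting transitions (see \cite{Kor,OK}) starts from this picture. As far as we know, it has not been proved.

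In this paper we prove it, in a sharp form. Theorem~\ref{main} states that, for large inverse temperature $\beta$, there are exactly two ergodic Gibbs measures $\mu^\pm$, that their chiralities are close to $\pm1$, and that
\[
\mu^\pm\big(u(x)\overline{u(y)}\big)\sim \mathsf a^2\,e^{\pm\iota\Q\cdot(x-y)}\,|x-y|^{-\eta}\,,\qquad \eta=\frac{1+O(\beta^{-1/2})}{\sqrt3\,\pi\beta}\,.
\]
It also gives all separated multipoint correlations and the Nelson--Kosterlitz relation \cite{NK} between $\eta$ and the stiffness. It says nothing about the transition points themselves.

An algebraic upper bound on the correlation follows from the method of McBryan and Spencer \cite{McS}. Discrete order has been obtained in other frustrated planar models by reflection positivity \cite{BCK}. Algebraic lower bounds are much harder. For the ferromagnet they are due to Fr\"ohlich and Spencer \cite{FS}, with later proofs in \cite{AHPS,EL}. These proofs pass to a dual height function with positive weights. The closest results to ours are the recent ones obtained by renormalization: the Gaussian limit of the discrete Gaussian model \cite{BPR}, the analysis of the Villain model in \cite{PW}, and the Gaussian limit of the spin field of the low-temperature ferromagnetic $XY$ and Villain models in \cite{OAI}. All of them concern unfrustrated models with a single phase.

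Frustration causes three difficulties. First, there are no Ginibre inequalities, and in a phase of given chirality the weight is not even in the angles, so that the dual weights are complex. Second, they decay more slowly than any Gaussian, so they are not small perturbations of a Gaussian in the usual norms. Third, chirality walls of all sizes interact with each other and with the vortices through a massless field, which rules out a convergent contour expansion of the usual kind.

We proceed as follows. In Section~\ref{sec:dual} we rewrite the model exactly as a gas of charges and complex dipoles coupled to a Gaussian free field. Each edge of a wall carries a charge in $\Z\pm\frac13$ (fractional charges on walls were predicted in \cite{Hal,Kor}). In Section~\ref{sec:gauss} we measure a function of the field by the cost of writing it as a superposition of complex exponentials. This norm accommodates the critical growth of the dual weights and needs no large-field regulator. In Section~\ref{sec:rg} we renormalize walls, vortices, and dipoles together, keeping the chirality as a label on the complement of the polymers. Sections~\ref{sec:phases} and~\ref{sec:corr} contain the classification of the phases and the asymptotics of the correlations.

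Several devices are borrowed. The polymer renormalization, and its use with marked points, follow \cite{BY,Bry,DH,Fal,BPR}. Assigning a small polymer to a single block is an idea of \cite{ABKM}. Polynomial finite-range decompositions are from \cite{Bau}, and the spreading of charges is from \cite{FS}. The expansion in Lemma~\ref{lem:coherent} is the one underlying Feichtinger's algebra \cite{Fei}. Labeled contours come from Pirogov--Sinai theory, and tuning by nested intervals goes back to \cite{BS}. We prove all the renormalization estimates that we use.

\section{Setting of the problem and statement of the main result}

\subsection{General notation}
We write $\iota$ for the imaginary unit. For functions on a finite set, $\la\cdot,\cdot\ra$ is the bilinear pairing, and $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_\infty$ are the $\ell^2$, $\ell^1$, $\ell^\infty$ norms. We first fix a large integer $L$ and then take $\beta$ large depending on $L$. The constants $C,c>0$ are independent of $L$, while $C_L,c_L>0$ may depend on $L$. None of them depends on $\beta$, on the volume, or on the scale.

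\subsection{The triangular lattice and the chirality}
The lattice $\L$ is generated by $\hat a_1=(1,0)$ and $\hat a_{2},\hat a_3=\frac12(-1,\pm\sqrt3)$. Edges are oriented as $(x,x+\hat a_i)$, and in formulas we identify an edge with its midpoint. A \emph{triangle} is an elementary triangle of $\L$, and a \emph{polygon} is a convex union of triangles. We set $o_T=1$ if $T$ points upward and $o_T=-1$ otherwise. Every edge $e$ lies in one upward triangle $T_e^+$ and one downward triangle $T^-_e$. The sublattice index $\mathrm c(x)\in\Z/3\Z$ is defined by $\Q\cdot x\equiv\frac{2\pi}3\mathrm c(x)$ modulo $2\pi$. It increases by $1$ along every oriented edge.

For $u=e^{\iota\theta}$ and $e=(x,y)$ we put $\omega_e:=\theta(y)-\theta(x)\in\R/2\pi\Z$. As in \cite{BCKO1}, the chirality is
\[
\chi(T):=\frac2{3\sqrt3}\sum_{e\subset T}\sin\omega_e\in[-1,1]\,.
\]

\subsection{Gibbs measures}
A probability measure on $(\mathbb S^1)^\L$ is a \emph{Gibbs measure} if, in every finite set, its conditional density given the other spins is proportional to $\exp(-\beta\sum\cos\omega_e)$, the sum being over the edges that meet the set. We use two classical facts. Every Gibbs measure is invariant under simultaneous rotations of the spins \cite{DS,Pfi}. The extreme points of the compact convex set of translation-invariant Gibbs measures are ergodic \cite[Theorem~14.15]{Geo}.

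In finite volume we work on the torus $\R^2/M\L$, $M=30L^N$, with a freely fluctuating twist. Let $E$ and $\T$ be its edges and triangles, and let
\[
\Omega_N:=\Big\{\omega\in(\R/2\pi\Z)^E\colon\sum_{e\subset T}\omega_e=0\text{ for all }T\in\T\Big\}\,.
\]
Let $\mu_N$ have density proportional to $\exp(-\beta\sum_e\cos\omega_e)$ with respect to the Haar measure of $\Omega_N$. Lifting $\omega$ to the plane and choosing $\theta(0)$ uniformly, we regard $\mu_N$ as a translation-invariant law of $u$. The Haar measure is invariant under changes of the individual spins, so every limit point of $(\mu_N)$ is a Gibbs measure. The \emph{twist} $\alpha$ is the sum of $\omega_e$ along a closed horizontal line of the torus.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
There exist $\beta_0,C_0,\kappa>0$ with the following property. For every $\beta\ge\beta_0$ there are numbers $\mathsf m,\mathsf a,\eta$ satisfying
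\[
|\mathsf m-1|+|\mathsf a-1|+|\sqrt3\,\pi\beta\eta-1|\le C_0\beta^{-1/2}
\]
such that the following statements hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item The translation-invariant Gibbs measures are the convex combinations of two ergodic measures $\mu^+$ and $\mu^-$. These are exchanged by $u\mapsto\bar u$, and $\mu^\pm(\chi(T))=\pm\mathsf m$. Moreover, $\mu_N\to\mu:=\frac12(\mu^++\mu^-)$.
\item As $|x-y|\to\infty$,
\[
\mu^\pm\big(u(x)\overline{u(y)}\big)=|x-y|^{-\eta}\Big(\mathsf a^2e^{\pm\iota\Q\cdot(x-y)}+O(|x-y|^{-\kappa})\Big)\,.
\]
\item Fix $n,n'\ge0$, $\Lambda\ge1$, and signs $\e_1,\dots,\e_n$ with zero sum. Let the sites $x_1,\dots,x_n$ and the triangles $T_{n+1},\dots,T_{n+n'}$ have mutual distances in $[r/\Lambda,\Lambda r]$, and set
\begin{equation}\label{def:O}
\O:=\prod_{i\le n}u(x_i)^{\e_i}\prod_{i>n}\chi(T_i)\,.
\end{equation}
Then, as $r\to\infty$,
\[
\mu(\O)=\prod_{i<i'\le n}|x_i-x_{i'}|^{\eta\e_i\e_{i'}}\Big(\frac12\sum_{\sigma=\pm1}\mathsf a^n(\sigma\mathsf m)^{n'}e^{\iota\sigma\Q\cdot\sum_i\e_ix_i}+O(r^{-\kappa})\Big)\,.
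\]
\item $\lim_{N\to\infty}\mu_N(\cos\alpha)=\exp(-2\pi\eta/\sqrt3)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} is proved in Sections~\ref{sec:phases} (Proposition~\ref{prop:phases}) and~\ref{sec:corr} (Proposition~\ref{prop:corr}).

\begin{remark}
The correlations in (iii) are those of $\chi=\sigma\mathsf m$ and $u(x)=\mathsf a\,e^{\iota\sigma\Q\cdot x}{:}e^{\iota\phi(x)}{:}$, where $\sigma$ is a fair sign and $\phi$ is an independent Gaussian free field. In (iv), a free energy $\frac\Upsilon2\int|\nabla\phi|^2$ would give $\mu_N(\cos\alpha)=\exp(-1/(\sqrt3\beta\Upsilon))$. With this definition of the stiffness $\Upsilon$, (iv) reads $\eta=1/(2\pi\beta\Upsilon)$.
\end{remark}

\begin{remark}
For small $\beta$, Dobrushin's criterion gives a unique Gibbs measure with exponentially decaying correlations. Hence the model has both a chiral transition and a transition from exponential to algebraic decay.
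\end{remark}

\section{Dual representation}\label{sec:dual}

Let $\Pi:=\{v\in\R^3\colon v_1+v_2+v_3=0\}$, and let $\pr$ be the orthogonal projection onto $\Pi$. We number the edges of a triangle by their directions. For a function $\psi$ on the edges and a function $\phi$ on the sites, we define $D\psi,d\phi\in\Pi^\T$ by
\[
D\psi(T):=o_T\pr(\psi|_T)\,,\qquad d\phi(T):=\big(\phi(y)-\phi(x)\big)_{(x,y)\subset T}\,.
\]
The range of $D$, the range of $d$, and the constant fields are mutually orthogonal. Their dimensions are $3M^2-1$, $M^2-1$, and $2$, so they span $\Pi^\T$. We set $\Delta:=D^*D$ and $\vec\Delta:=DD^*+dd^*$. Then $0\le\Delta\le2$. Since $d^*d$ is twice the graph Laplacian, $0\le\vec\Delta\le18$. If $\psi$ is affine, then $D\psi$ is constant, $|D\psi|^2=\frac18|\nabla\psi|^2$, and $\Delta\psi=0$.

We introduce a parameter $|s|\le\frac1{10}$, to be tuned later, and put
\[
b:=\tfrac14\beta(1+s)\,,\qquad\delta_*:=|s|+\beta^{-1/2}\,.
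\]
We denote by $\E$ the expectation for the density proportional to $e^{-\|D\psi\|^2/2}$ on $\R^E/b^{-1/2}\Z\mathbf 1$, where $\mathbf 1$ is the constant function.

By an \emph{observable} we mean $1$, or $e^{\iota\alpha}$, or a function \eqref{def:O}. In the last case, for $i\le n$ we let $T_i$ be the upward triangle with lower left vertex $x_i$. We assume that $T_1,\dots,T_{n+n'}$ are distinct and call them \emph{marks}. For $\sigma=\pm1$ we set
\[
c_i^0(\sigma):=e^{\iota\sigma\e_i\Q\cdot x_i}\quad(i\le n)\,,\qquad c_i^0(\sigma):=\sigma\quad(i>n)\,.
\]
Apart from its chiralities, an observable equals $e^{\iota\la\gamma,\omega\ra}$, where $\gamma\in\Z^E$ is a sum of paths. A \emph{splitting} of $\gamma$ is a family $\gamma^T\in\Z^3$ with $\gamma_e=\gamma_e^{T_e^+}+\gamma_e^{T_e^-}$. Let $\Sigma\gamma^T$ be the sum of the entries of $\gamma^T$. Changing the splitting on one edge moves any integer from one triangle to its neighbor, and $\sum_e\gamma_e\equiv\sum_i\e_i\mathrm c(x_i)$ modulo $3$. So we can arrange that, modulo $3$,
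\begin{equation}\label{eq:split}
\Sigma\gamma^{T_i}\equiv\e_i\mathrm c(x_i)\quad(i\le n)\,,\qquad\Sigma\gamma^T\equiv0\quad\text{for all other }T\,.
\end{equation}
We put $g(T):=b^{-1/2}\pr\gamma^T$ and write $g=H-D\Theta$ with $D^*H=0$.

For labels $\sigma\in\{\pm1\}^\T$ we define the fractional charges $q^\sigma_e:=\frac13(\sigma_{T_e^+}-\sigma_{T_e^-})$. Finally, for $h\colon\Pi\to\mathbb C$ we set
\[
[h]:=\inf\Big\{\int e^{|k|^2/2+3|k|+3|a|}\,d|\nu|\colon h(v)=\int_{\Pi\times\Pi}e^{(k+\iota a)\cdot v}\,d\nu(k,a)\Big\}\,,
\]
where $\nu$ ranges over complex measures.

\begin{proposition}\label{prop:dual}
Fix $\upsilon\in[0,1]$. There are functions $h,h^\chi$ on $\Pi$, continuous in $s$, invariant under permutations of the coordinates, and conjugated by $v\mapsto-v$, such that
\begin{equation}\label{est:h}
[h]+[h^\chi]\le C\delta_*\,,\qquad\big[h-s(\upsilon-\tfrac12|v|^2)\big]\le C(\beta^{-1/2}+s^2)\,.
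\end{equation}
For every observable, $\mu_N(\O)=e^{-\|H\|^2/2}Z(\O)/Z(1)$, where
\begin{equation}\label{eq:Z}
Z(\O):=\sum_{\sigma}\sum_{q\in q^\sigma+\Z^E}\prod_ic_i^0(\sigma_{T_i})\,\E\Big[e^{2\pi\iota\sqrt b\la q,\psi+\Theta\ra}\prod_T\Big(1+h_T\big(\sigma_T(D\psi+H)(T)\big)\Big)\Big]\,.
\end{equation}
Here $h_T=h^\chi$ on the marks $T_i$ with $i>n$, and $h_T=h$ elsewhere.
\end{proposition}

To prove \eqref{est:h} we use the following criterion. For complex $v$ we write $v^2:=v\cdot v$.

\begin{lemma}\label{lem:coherent}
Suppose that $f(v):=h(v)e^{-v^2/2}$ is holomorphic near $\{|\operatorname{Im}v|\le4\}$ and bounded there by $\delta e^{-4|\operatorname{Re}v|}$. Then $[h]\le C\delta$.
\end{lemma}
\begin{proof}
Let $\hat f(k,a):=(2\pi)^{-2}\int f(v)e^{-|v-k|^2/2-\iota a\cdot v}\,dv$. Shifting the contour by $-4\iota a/|a|$ gives $|\hat f(k,a)|\le C\delta e^{-4|a|-4|k|}$. From $f(v)=\pi^{-1}\int f(v)e^{-|v-k|^2}dk$ and Fourier inversion we get
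\[
h(v)=\pi^{-1}\iint e^{(k+\iota a)\cdot v}e^{-|k|^2/2}\hat f(k,a)\,da\,dk\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
\step{1}{Separating the two wells} Let $\mathbb G$ be the group of triples in $\R/2\pi\Z$ with zero sum. The Boltzmann weight is proportional to $\prod_TW(\omega|_T)$, where
\[
W(\omega):=\exp\Big(-\frac\beta2\sum_{i=1}^3\big(\cos\omega_i+\tfrac12\big)\Big)\,.
\]
Let $\omega_*:=\frac{2\pi}3(1,1,1)$, and write $W(\omega_*+\vartheta)=e^{-\beta\mathcal V(\vartheta)}$ for $\vartheta\in\Pi$. Then $4\mathcal V$ is the squared length of the sum of the three spins, and $\mathcal V(\vartheta)=\frac18|\vartheta|^2+O(|\vartheta|^3)$.

Let $\Pi_0:=\{\vartheta\in\Pi\colon\vartheta_i>-2\pi/3\text{ for all }i\}$. Up to a null set, $\mathbb G$ is the disjoint union of $\omega_*+\Pi_0$ and $-(\omega_*+\Pi_0)$. Let $\mathsf p$ be the convolution of $1_{\Pi_0}$ with the centered Gaussian on $\Pi$ of covariance $\beta^{-1}$, and put $\mathsf F:=e^{-\beta\mathcal V}\mathsf p$. Then
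\[
W=W_++W_-\,,\qquad W_\sigma(\omega):=\sum_{\vartheta\in\Pi\colon\sigma(\omega_*+\vartheta)=\omega}\mathsf F(\vartheta)\,.
\]

\step{2}{The weight of one well} The function $\mathsf F$ is entire. If $|\vartheta'|\le10\beta^{-1/2}$, then
\[
|\mathsf F(\vartheta+\iota\vartheta')|\le C\mathsf F(\vartheta)\le Ce^{-\beta\mathcal V(\vartheta)-\beta\dist(\vartheta,\Pi_0)^2/2}\le Ce^{-c\beta|\vartheta|^2}\,.
\]
The last inequality holds because $0$ is the only zero of $\mathcal V$ in $\overline\Pi_0$. If moreover $|\vartheta|$ is small, then $|1-\mathsf p(\vartheta+\iota\vartheta')|\le Ce^{-c\beta}$. Using Taylor's formula for $|\operatorname{Re}y|\le\beta^{1/6}$ and the displayed bound elsewhere, we obtain
\[
\big|\mathsf F(2\beta^{-1/2}y)-e^{-y^2/2}\big|\le C\beta^{-1/2}e^{-c|\operatorname{Re}y|^2}\qquad\text{for }|\operatorname{Im}y|\le5\,.
\]
Hence $f_0(v):=\frac1{2\pi}\int_\Pi\mathsf F(2\beta^{-1/2}y)e^{\iota v\cdot y}dy$ differs from $e^{-v^2/2}$ by at most $C\beta^{-1/2}e^{-5|\operatorname{Re}v|}$ for $|\operatorname{Im}v|\le6$. We define $f$ and $h$ by
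\[
f(v):=(1+s\upsilon)f_0(\sqrt{1+s}\,v)=e^{-v^2/2}(1+h(v))\,.
\]
We define $h^\chi$ in the same way, with $\mathsf F$ multiplied by the chirality of $\omega_*+\vartheta$. This factor is $1+O(|\vartheta|^2)$ and is bounded in the strip. Expanding in $s$ and applying Lemma~\ref{lem:coherent} gives \eqref{est:h}. The symmetries of $h$ and $h^\chi$ hold because $\mathsf F$ is real and permutation invariant.

\step{3}{Poisson summation} For $\mathsf n\in\Z^3$,
\[
\int_{\mathbb G}W_\sigma(\omega)e^{\iota\mathsf n\cdot\omega}d\omega=\mathrm{const}\cdot e^{2\pi\iota\sigma\Sigma\mathsf n/3}f\big(\sigma b^{-1/2}\pr\mathsf n\big)\,.
\]
The characters of $\mathbb G^\T$ that are trivial on the subgroup $\Omega_N$ are $(o_T\mathsf n|_T)_T$ with $\mathsf n\in\Z^E/\Z\mathbf1$. So, for any $\gamma$ and any splitting, the integral of $e^{\iota\la\gamma,\omega\ra}\prod_TW$ over $\Omega_N$ is a fixed constant times
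\[
\sum_\sigma\sum_{\mathsf n}e^{2\pi\iota\la q^\sigma,\mathsf n\ra}\prod_Te^{2\pi\iota\sigma_T\Sigma\gamma^T/3}f\big(\sigma_T(b^{-1/2}D\mathsf n+g)(T)\big)\,.
\]
Note that $\sum_eq^\sigma_e=\sum_To_T\sigma_T$ is an integer. By Poisson summation in $\psi=b^{-1/2}\mathsf n$, the last expression is a fixed constant times
\begin{equation}\label{eq:poisson}
\sum_\sigma\sum_{q\in q^\sigma+\Z^E}\int e^{2\pi\iota\sqrt b\la q,\psi\ra}\prod_Te^{2\pi\iota\sigma_T\Sigma\gamma^T/3}f\big(\sigma_T(D\psi+g)(T)\big)\,d\psi\,.
\end{equation}
An insertion of $\chi(T)$ produces a factor $\sigma_T$ and replaces $h$ by $h^\chi$. We now replace $\psi$ by $\psi+\Theta$, and we use \eqref{eq:split} and $\|D\psi+H\|^2=\|D\psi\|^2+\|H\|^2$. This gives \eqref{eq:Z}.
\end{proof}

\section{Gaussian integration}\label{sec:gauss}

\subsection{Smoothing}
Let $\ell_j:=L^j$. Define the Fej\'er polynomial $\Phi_m$, of degree $m-1$, by $\Phi_m(18\sin^2\varphi)=\sin^2(m\varphi)/(m\sin\varphi)^2$. For $1\le j\le N$ set
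\[
w_j:=\tfrac12(\Phi_m^4+\Phi_{m+1}^4)\,,\qquad m=\lfloor\ell_j/100\rfloor\,.
\]
Then $w_j(0)=1$, and for $\tau\in[0,18]$
\begin{equation}\label{est:w}
0<w_j(\tau)\le C(1+\ell_j^2\tau)^{-4}\,,\qquad1-w_j(\tau)\ge c\min\{1,\ell_j^2\tau\}\,.
\end{equation}
We also write $w_j$ for $w_j(\Delta)$ on $\R^E$ and for $w_j(\vec\Delta)$ on $\Pi^\T$, so that $w_jD^*=D^*w_j$. These operators have range at most $\ell_j/10$. Let $\CC_j$ be the polynomial $(1-w_j(\tau)^2)/\tau$ evaluated at $\Delta$. It has range at most $\ell_j/5$, and \eqref{est:w} gives
\begin{equation}\label{est:C}
\CC_j\ge c(\Delta+\ell_j^{-2})^{-1}\,,\qquad D\CC_jD^*\le1-w_j(\vec\Delta)^2<1\,.
\end{equation}
Let $\xi_j$ be a centered Gaussian field with covariance $\CC_j$, and define
\[
\S_jF(\psi):=\E_{\xi_j}F(w_j\psi+\xi_j)\,.
\]
The field $w_j\psi+\xi_j$ has the same law as $\psi$, so $\E\S_jF=\E F$. Moreover, $\S_j$ factorizes over functions that depend on sets at distance greater than $\ell_j/5$.

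\begin{lemma}\label{lem:kernel}
The kernels of $w_j(\Delta)$ and $w_j(\vec\Delta)$ are bounded by $C\ell_j^{-2}$. In particular these operators have norm at most $C$ on $\ell^1$. For every edge $e'$ there is a smooth function $\tilde w$ on the plane such that
\[
|w_j(e,e')-\tilde w(e)|\le C\ell_j^{-4}\,,\qquad|\nabla^l\tilde w|\le C\ell_j^{-2-l}\quad(0\le l\le3)\,.
\]
\end{lemma}
\begin{proof}
Since the range is finite, we may work in the plane. We take the Fourier transform of each of the three families of edges, using the midpoints as positions. The symbol $\hat\Delta(p)$ has diagonal entries $\frac43$ and off-diagonal entries $-\frac23\cos(p\cdot\hat a_i/2)$, where $i$ is the third index. Thus $\hat\Delta(p)=2\pr+O(|p|^2)$.

We have $\|\psi(\cdot+\hat a_i)-\psi\|\le C\|D\psi\|$, so $\hat\Delta(p)\ge c|p|^2$ on the Brillouin zone. The same bound holds for the symbol of $\vec\Delta$, whose spectrum for $p\ne0$ is the union of those of the symbols of $\Delta$ and $d^*d$. By \eqref{est:w}, both symbols of $w_j$ are bounded by $C(1+\ell_j|p|)^{-8}$. This gives the first claim.

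Next,
\[
\|\pr w_j(\hat\Delta)\|\le\tfrac12\|\hat\Delta w_j(\hat\Delta)\|+C|p|^2\|w_j(\hat\Delta)\|\le C\ell_j^{-2}(1+\ell_j|p|)^{-6}\,,
\]
which integrates to $C\ell_j^{-4}$. The three rows of $(1-\pr)w_j(\hat\Delta)$ are equal, and their inverse Fourier transform defines $\tilde w$.
\end{proof}

\subsection{Norms}
A \emph{source} is a pair $\z=(\rho,k)\in\R^E\times\Pi^\T$ with $\sum_e\rho_e\in2\pi\sqrt b\,\Z$. It is \emph{neutral} if this sum vanishes. We associate with it the complex function $\zeta:=\iota\rho+D^*k$ and the weights
\[
\ww_j(\z):=(1+\|\rho\|_1)^3\exp\big(\tfrac12\|k\|^2+\|k\|_1/\ell_j\big)\,,\qquad\ww_j^+(\z):=\ww_j(\z)e^{\|k\|_1/\ell_j}\,.
\]
Given a region of the torus, we define
\[
\|F\|_j:=\inf\Big\{\int\ww_j\,d|\nu|\colon F(\psi)=\int e^{\la\zeta,\psi\ra}d\nu(\z)\Big\}\,,
\]
where $\nu$ ranges over complex measures on the sources supported in that region. We define $\|F\|_j^+\ge\|F\|_j$ in the same way, using $\ww_j^+$. The \emph{neutral part} $F^0$ is the average of $F(\psi+t\mathbf1)$ over $t\in[0,b^{-1/2}]$. It is represented by the restriction of $\nu$ to the neutral sources.

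If $F_1$ and $F_2$ are associated with disjoint regions, then the squares $\|k\|^2$ add. Together with $\E e^{\la k,D\psi\ra}\le e^{\|k\|^2/2}$, this gives
\begin{equation}\label{est:basic}
\|F_1F_2\|_j\le\|F_1\|_j\|F_2\|_j\,,\qquad|\E F|\le\|F\|_j\,,\qquad|F(\psi)|\le\|F\|_j\,e^{\|D\psi\|^2/2}\,.
\end{equation}

From now on, in a step from scale $j$ to scale $j+1$, we abbreviate $\ell=\ell_j$, $\ell'=\ell_{j+1}$, $w=w_{j+1}$, $\CC=\CC_{j+1}$, and $\S=\S_{j+1}$. We have
\[
\S e^{\la\zeta,\psi\ra}=G(\z)e^{\la w\zeta,\psi\ra}\,,\qquad G(\z):=e^{\la\zeta,\CC\zeta\ra/2}\,,
\]
and $w\zeta$ is associated with the source $w\z:=(w\rho,wk)$. By \eqref{est:C}, $\la D^*k,\CC D^*k\ra+\|wk\|^2\le\|k\|^2$. By Lemma~\ref{lem:kernel}, $2\|wk\|_1/\ell'\le\|k\|_1/(2\ell)$ for $L$ large. Therefore
\begin{equation}\label{est:source}
|G(\z)|\,\ww_{j+1}^+(w\z)\le e^{-\la\rho,\CC\rho\ra/2}(1+\|w\rho\|_1)^3\exp\big(\tfrac12\|k\|^2+\tfrac12\|k\|_1/\ell\big)\,.
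\end{equation}
In particular $|G(\z)|\le e^{\|k\|^2/2}$ and, if the region is enlarged by $\ell'/10$,
\begin{equation}\label{est:S}
\|\S F\|_{j+1}^+\le C\|F\|_j\,.
\end{equation}

To improve \eqref{est:S} for functions with small support, we first treat small sources. We write $|\zeta|_j:=\ell_j^2\|\zeta\|_\infty$.

\begin{lemma}\label{lem:cauchy}
Let $R$ be a polygon of diameter at most $2\ell_j$, and let $\zeta,\zeta'$ be complex functions on its edges with zero sum. Then, with sources in $R$,
\[
\|\la\zeta,\psi\ra\|_j^+\le C|\zeta|_j\,,\qquad\|\la\zeta,\psi\ra\la\zeta',\psi\ra\|_j^+\le C|\zeta|_j|\zeta'|_j\,.
\]
If $|\zeta|_j\le\frac12$ and $l\le3$, then $\|e^{\la\zeta,\psi\ra}-\sum_{i<l}\la\zeta,\psi\ra^i/i!\|_j^+\le C|\zeta|_j^l$.
\end{lemma}
\begin{proof}
Suppose that $|\zeta|_j\le1$. By the discrete Poincar\'e inequality in $R$ and duality, $\operatorname{Re}\zeta=D^*k$ with $k$ supported in $R$ and $\|k\|\le C\ell_j\|\zeta\|\le C$. Then $\|k\|_1\le C\ell_j$ and $\|\operatorname{Im}\zeta\|_1\le C$, so $\|e^{\la\zeta,\psi\ra}\|_j^+\le C$. All three claims follow from Cauchy's formula, applied to $e^{\la t\zeta,\psi\ra}$ on $|t|=1/|\zeta|_j$ and to $e^{\la t\zeta+t'\zeta',\psi\ra}$ on circles of half this size.
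\end{proof}

Let $j\ge1$, let $\z$ be supported within distance $10\ell$ of a point $y$, and put $|\z|:=\|\rho\|_1+\|k\|_1/\ell$. Fix $e'$, and let $\phi_l$ be the Taylor polynomial at $y$, of degree less than $l$, of the function $\tilde w$ of Lemma~\ref{lem:kernel}. We have $|\la\zeta,\phi\ra|\le|\z|(\|\phi\|_\infty+\ell\|D\phi\|_\infty)$, the norms being taken on the support. Since $\ell\,\ell'^{-2}\le L^{-3}$, it follows that
\begin{equation}\label{est:multipole}
|w\zeta(e')-\la\zeta,\phi_l\ra|\le C|\z|\,\ell'^{-2}L^{-l}\qquad(l=1,2,3)\,.
\end{equation}

\begin{lemma}\label{lem:taylor}
Let $j\ge1$, and let $F$ have sources within distance $10\ell$ of $y$. Let $\mathrm T_lF$ be the Taylor polynomial of $\S F^0$ at $\psi=0$ of degree less than $l$. Then for $l=1,3$, with sources within distance $\ell'/5$ of $y$,
\[
\|\S F-\mathrm T_lF\|_{j+1}^+\le CL^{-l}\|F\|_j\,.
\]
\end{lemma}
\begin{proof}
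It suffices to consider $F=e^{\la\zeta,\psi\ra}$ and to prove the bound with $\ww_j(\z)$ in place of $\|F\|_j$.

Suppose that $\z$ is not neutral. Let $\phi$ be a cut-off function at scale $\ell'$ that equals $1$ on the support. By \eqref{est:C},
\[
4\pi^2b\le\la\rho,\phi\ra^2\le\la\rho,\CC\rho\ra\la\phi,\CC^{-1}\phi\ra\le C\la\rho,\CC\rho\ra\,.
\]
So \eqref{est:source} gains a factor $e^{-cb}\le L^{-3}$.

Suppose that $\z$ is neutral. Then \eqref{est:multipole} gives $|w\zeta|_{j+1}\le C|\z|/L$ and $\|w\rho\|_1\le C|\z|/L$. We apply Lemma~\ref{lem:cauchy} in a hexagon around $y$. If $|w\zeta|_{j+1}\le\frac12$, the remainder has norm at most $C|G(\z)|(|\z|/L)^l$. Otherwise $|\z|\ge cL$, and we bound the exponential by \eqref{est:source} and the polynomial by Lemma~\ref{lem:cauchy}. In both cases the norm is at most
\[
CL^{-l}(1+|\z|)^3\exp\big(\tfrac12\|k\|^2+\tfrac12\|k\|_1/\ell\big)\le CL^{-l}\ww_j(\z)\,.\qedhere
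\]
\end{proof}

\section{Renormalization}\label{sec:rg}

\subsection{Polymers and activities}
A \emph{$j$-block} is a closed elementary triangle of $\ell_j\L$ in the torus. For a union $X$ of $j$-blocks, we denote by $|X|$ their number, by $X^c$ the union of the other $j$-blocks, and by $\overline X$ the smallest union of $(j+1)$-blocks containing $X$. A \emph{polymer} $Y$ is a nonempty connected union of blocks. It is \emph{small} if $|Y|\le9$ and \emph{large} otherwise. We denote by $Y^*$ its $\ell_j/5$-neighborhood. Disjoint polymers are at distance at least $\sqrt3\,\ell_j/2$.

\begin{lemma}\label{lem:geometry}
If $Y$ is small, then $\partial Y$ is connected. If $Y$ is large, then $|\overline Y|\le\frac34|Y|$.
\end{lemma}
\begin{proof}
We regard a small polymer as a subset of the plane. Suppose that $Y^c$ has a bounded component. Every block outside this component that touches it belongs to $Y$. There are three such blocks above its highest vertex, three below its lowest vertex, and two on each side in any row that it occupies. This gives $|Y|\ge10$. So both $Y$ and $Y^c$ are connected, and $\partial Y=Y\cap Y^c$ is connected because the plane is unicoherent.

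By walking around a spanning tree, any polymer can be covered by $1+C|Y|/L$ discs of radius $\ell_{j+1}/5$. Such a disc meets at most three lines of $\ell_{j+1}\L$, and hence at most seven $(j+1)$-blocks. So $|\overline Y|\le7+C|Y|/L$, which is at most $\frac34|Y|$ for $|Y|\ge10$.
\end{proof}

Let $\M_j$ be the union of the $j$-blocks that contain marks. We only consider polymers that contain every component of $\M_j$ that they meet, and we call them \emph{marked} if they contain a mark. An \emph{activity} is a family of functions $K(Y,\sigma,\psi)$, indexed by the polymers $Y$ and the continuous labels $\sigma\colon\partial Y\to\{\pm1\}$. Its partition function is
\[
\ZZ_j(K):=\sum_{X\supset\M_j}\ \sum_{\substack{\sigma\colon X^c\to\{\pm1\}\\\text{continuous}}}\ \prod_{Y\text{ component of }X}K(Y,\sigma|_{\partial Y},\psi)\,.
\]
By Lemma~\ref{lem:geometry}, the label of a small polymer is a single sign. We put $\Gamma:=2^{4L^2}$ and $A:=\Gamma^{20}$, and we define
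\[
\|K\|_Y:=\max_\sigma A^{|Y|-1}\|K(Y,\sigma)\|_j\,,\qquad\|K\|:=\max_Y\|K\|_Y\,,
\]
with sources in $Y^*$. The norms $\|K\|_Y^+$ and $\|K\|^+$ are defined similarly.

Given functions $c_i(\sigma)$, we define the activity $P_j[c]$ as follows. It equals $\prod_{T_i\subset Y}c_i(\sigma)$ if $Y$ is a component of $\M_j$ and $\sigma$ is constant, and it vanishes otherwise.

\subsection{The first step}
We choose $\upsilon:=\frac12\E|D\xi_1(T)|^2$, which lies in $[0,1]$ by \eqref{est:C}. Let $\mathcal U_1$ be the activity that equals $\frac12\sum_{T\subset B}|Dw_1\psi(T)|^2$ on each $1$-block $B$ and vanishes on other polymers. By Lemmas~\ref{lem:kernel} and~\ref{lem:cauchy}, $\|\mathcal U_1\|^+\le C$.

\begin{proposition}\label{prop:first}
Suppose that $\delta_*\le c_L$ and $\|H\|_\infty\le1$. There is an activity $K_1^\O$ with $Z(\O)=\E\ZZ_1(K_1^\O)$ such that, if $V$ contains $n_V$ marks,
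\begin{equation}\label{est:first}
\|K_1^\O-P_1[c^0]\|_V^+\le C_L^{1+n_V}2^{-|V|}\delta_*\,.
\end{equation}
For $\O=1$ the activity $K_1:=K_1^1$ satisfies $\|K_1+s\,\mathcal U_1\|^+\le C_L(\beta^{-1/2}+s^2)$.
\end{proposition}
\begin{proof}
\step{1}{Definition} We expand the product in \eqref{eq:Z}. A term is indexed by $\sigma$, $q$, and the set $\mathcal X$ of triangles that carry a factor $h_T$. Let $\mathcal E:=\{e\colon q_e\ne0\}$. This set contains every edge that separates two different labels.

Call a triangle \emph{active} if it is a mark, belongs to $\mathcal X$, or touches an edge of $\mathcal E$. Let $U$ be the union of the $1$-blocks that contain active triangles. The six labels around any site of $U^c$ agree, so $\sigma$ induces a continuous label on $U^c$. When $U$ and this label are fixed, the remaining sum factorizes over the components $V$ of $U$. We apply $\S_1$ to each term, and we define $K_1^\O(V,\sigma)$ as the factor belonging to $V$.

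Modulo $3$, the chain $3q$ is the boundary of $\sum_T\sigma_TT$, with all triangles oriented counterclockwise. Its restriction to $V$ is therefore a cycle modulo $3$. So for $m\in\Z^E$
\begin{equation}\label{eq:cycle}
\sum_{e\subset V}q_em_e\in\Z\quad\text{if, modulo $3$, $m$ is a gradient on $V$.}
\end{equation}
Since $3$ divides $M$, we may take $m=\mathbf1$, the gradient of $\mathrm c$. Hence the total charge in $V$ is an integer.

\step{2}{Estimate} We represent each $h_T$ by exponentials. A term belonging to $V$ becomes a superposition of sources $(\rho,k)$, where $\rho=2\pi\sqrt b\,q+D^*a$ and $a,k$ are supported in $\mathcal X$. The field $H$ contributes a factor of modulus at most $e^{\|k\|_1}$. By \eqref{est:C}, $\CC_1\ge c$, and so
\[
e^{-\la\rho,\CC_1\rho\ra/2}(1+C\|\rho\|_1)^3\le C^{1+|\mathcal X|+|\mathcal E|}e^{-\|\rho\|_1}\le C^{1+|\mathcal X|+|\mathcal E|}e^{-2\pi\sqrt b\|q\|_1+\sqrt3\|a\|_1}\,.
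\]
We have $|q_e|\ge\frac13$ on $\mathcal E$ and $e^{-2\sqrt b}\le\delta_*^2$. Also, $q$ determines the labels in $V$ up to a sign. By \eqref{est:source} with $j=0$ and \eqref{est:h}, the terms with given $(\mathcal X,\mathcal E)$ have total norm at most
\[
C(C\delta_*)^{|\mathcal X|}(C\delta_*^2)^{|\mathcal E|}\,.
\]
There are at most $C_L^{|V|}$ choices of $(\mathcal X,\mathcal E)$, and $|V|\le n_V+|\mathcal X|+10|\mathcal E|$. The terms with $\mathcal X=\mathcal E=\emptyset$ give $P_1[c^0]$. This proves \eqref{est:first} and justifies the rearrangements in Step~1.

For $\O=1$, the terms with $\mathcal E\ne\emptyset$ or $|\mathcal X|\ge2$ contribute at most $C_L\delta_*^2$. The other terms give $\sum_{T\subset B}\S_1h(\sigma D\psi(T))$ on single blocks $B$. By \eqref{est:h} and the choice of $\upsilon$, this equals $-s\,\mathcal U_1(B)$ up to $C_L(\beta^{-1/2}+s^2)$.
\end{proof}

\subsection{The general step}
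Let $K$ be an activity at scale $1\le j<N$, and let a number $t(B')$ be given for each $(j+1)$-block $B'$. To every component $Y$ of a set $X$ in $\ZZ_j(K)$ we assign a polymer $\pi(Y)$ at scale $j+1$, as follows.
\begin{itemize}
\item If $Y$ is large, then $\pi(Y):=\overline Y$.
\item If $Y$ is small and marked, then $\pi(Y)$ is the union of the $(j+1)$-blocks that contain its marks.
\item If $Y$ is small and unmarked, we choose a block $B\subset Y$, each with weight $1/|Y|$, and set $\pi(Y):=\overline B$.
\end{itemize}
We multiply $\ZZ_j(K)$ by $\prod_{B'}(1-t(B'))=\sum_{\mathcal W}\prod_{B'\subset\mathcal W}(-t(B'))$, where $\mathcal W$ runs over all unions of $(j+1)$-blocks, and we put $U:=\mathcal W\cup\bigcup_Y\pi(Y)$. The label extends continuously over each small component. It is then defined outside the large components, and in particular on $U^c$.

Fix $U$ and the label on $U^c$. Each $Y$ lies within distance $9\ell$ of $\pi(Y)$, so polymers assigned to different components $V$ of $U$ are automatically disjoint. Hence the remaining sum factorizes over these components. We define $K'(V,\sigma)$ by applying $\S$ to the factor belonging to $V$:
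\begin{equation}\label{def:step}
K'(V,\sigma):=\S\sum\ \prod_{B'\subset\mathcal W}(-t(B'))\prod_YK(Y,\tilde\sigma)\,.
\end{equation}
Here we sum, with the above weights, over $\mathcal W$ and over families of disjoint polymers that cover the marks in $V$ and satisfy $\mathcal W\cup\bigcup\pi(Y)=V$. We also sum over the continuous extensions $\tilde\sigma$ of $\sigma$ to the $j$-blocks of $V$ outside the large polymers. A small polymer receives the label of its chosen or marked blocks.

Before smoothing, the sources lie within distance $10\ell\le\ell'/10$ of $V$. So $\S$ factorizes, $K'(V)$ has sources in $V^*$, and
\begin{equation}\label{eq:step}
\prod_{B'}(1-t(B'))\ \E\ZZ_j(K)=\E\ZZ_{j+1}(K')\,.
\end{equation}

\begin{lemma}\label{lem:count}
Let $\varpi(Y):=A^{-1}$ for large $Y$ and $\varpi(Y):=A\Gamma^9$ for small $Y$. The sum of any family of terms in \eqref{def:step} has $\|\cdot\|_V^+$-norm at most
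\[
C\,2^{-|V|}A^{-1}\max\ \prod_{B'\subset\mathcal W}A\Gamma|t(B')|\ \prod_Y\varpi(Y)\|K\|_Y\,,
\]
where the maximum is over the terms of the family. The same holds if different activities are used in different factors.
\end{lemma}
\begin{proof}
There are at most $2^{|V|}$ choices of $\mathcal W$, at most $2^{2L^2|V|}$ choices of the polymers, and at most $2^{L^2|V|}$ choices of the labels. The product of these numbers is at most $(\Gamma/2)^{|V|}$, and the choices of blocks have total weight at most one. We bound each term by \eqref{est:basic} and \eqref{est:S}, and we use $|V|\le|\mathcal W|+\sum_Y|\pi(Y)|$.

It remains to check that $(A\Gamma)^{|\pi(Y)|}A^{1-|Y|}\le\varpi(Y)$. For small $Y$ this follows from $|\pi(Y)|\le|Y|\le9$. For large $Y$, Lemma~\ref{lem:geometry} bounds the left-hand side by $A^{1-|Y|/5}\le A^{-1}$.
\end{proof}

Suppose that $\|K\|_Y\le y\le c_L$ for all unmarked $Y$, and that $|t|\le CL^2y$. For an unmarked block $B'$ we set
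\[
\mathcal DK(B',\sigma):=\sum_{B\subset B'}\S F_B-t(B')\,,\qquad F_B:=\sum_{Y\supset B\text{ small}}\frac{K(Y,\sigma)}{|Y|}\,,
\]
and we let $\mathcal DK$ vanish on other polymers. Note that $\|F_B\|_j\le Cy$. For unmarked $V$, every term of $K'-\mathcal DK$ consists of a single large polymer or has at least two factors. So Lemma~\ref{lem:count} gives
\begin{equation}\label{est:linear}
\|K'-\mathcal DK\|_V^+\le CA^{-2}y+C_Ly^2\le y/L\,.
\end{equation}

\subsection{Tuning of the stiffness}
In this subsection there are no marks. We call an activity \emph{even} if it is covariant under the translations of $\ell_j\L$ and $K(Y,-\sigma,-\psi)=K(Y,\sigma,\psi)$. We call it \emph{symmetric} if, in addition, $K(Y,\sigma,-\psi)=\overline{K(Y,\sigma,\psi)}$ and
\[
K\big(\mathsf gY,\sigma\circ\mathsf g^{-1},\pm\psi\circ\mathsf g^{-1}\big)=K(Y,\sigma,\psi)
\]
for every isometry $\mathsf g$ of $\ell_j\L$. The sign is $-$ exactly when $\mathsf g$ exchanges upward and downward triangles. By \eqref{eq:Z}, $K_1$ is symmetric.

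For even $K$ we choose
\begin{equation}\label{def:t}
t(B'):=\sum_{B\subset B'}\mathrm T_1F_B\,.
\end{equation}
This number does not depend on the label, and $|t|\le CL^2\|K\|$. If $K$ is symmetric, it is real and the same for all blocks. The step preserves evenness and symmetry.

Let $\psi_v(e):=v\cdot e/\ell_j$ for $v\in\R^2$. Using a fixed block $B$ and the label $+$, we define the linear functional
\[
\s_j(K):=\partial^2_{v_1}\big|_{v=0}\S F_B^0(\psi_v)\,.
\]
It satisfies $|\s_j(K)|\le C\|K\|$, and it is real on symmetric activities. Since $w$ fixes affine functions, $\s_1(\mathcal U_1)=\frac18$.

\begin{proposition}\label{prop:bulk}
Let $K$ be even with $\|K\|\le c_L$. Then $\|K'\|^+\le CL\|K\|$. If $K$ is symmetric, then
\[
\|K'-\s_j(K)\,\mathcal U_{j+1}\|^+\le CL^{-1}\|K\|\,,
\]
where $\mathcal U_{j+1}$ is a fixed activity with $\|\mathcal U_{j+1}\|^+\le C$ and $\s_{j+1}(\mathcal U_{j+1})=1$.
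\end{proposition}
\begin{proof}
The first claim follows from \eqref{est:linear} and from Lemma~\ref{lem:taylor} with $l=1$, summed over the $L^2$ blocks of $B'$.

Let $K$ be symmetric, and let $\nu_B$ represent $F_B^0$, with $\int\ww_j\,d|\nu_B|\le C\|K\|$. By \eqref{est:linear} and Lemma~\ref{lem:taylor} with $l=3$, up to an error $CL^{-1}\|K\|$ the activity $K'$ is supported on single blocks $B'$, where it equals
\[
\sum_{B\subset B'}\Big(\la w\zeta_B,\psi\ra+\frac12\int G(\z)\la w\zeta,\psi\ra^2d\nu_B\Big)\,,\qquad\zeta_B:=\int G(\z)\,\zeta\,d\nu_B\,.
\]
We apply Lemma~\ref{lem:cauchy} in a polygon that contains the $\ell'/9$-neighborhood of $B'$ and is contained in $(B')^*$.

\step{1}{Linear terms} The function $\zeta_B$ is the gradient at $0$ of $\psi\mapsto\E_\xi F_B^0(\psi+\xi)$, so it inherits the symmetries of $K$. It has zero sum and is invariant under the rotation by $2\pi/3$ about the center $y_B$ of $B$. It changes sign under the isometries that exchange upward and downward blocks. Hence, for every quadratic polynomial $\phi$,
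\[
\la\zeta_B,\phi\ra=\lambda_0\,o_B\operatorname{tr}\nabla^2\phi\,,
\]
where $o_B$ is the orientation of $B$, $\lambda_0$ does not depend on $B$, and $|\lambda_0|\le C\ell^2\|K\|$. By \eqref{est:multipole},
\[
\sum_Bw\zeta_B(e')=\lambda_0\sum_Bo_B\operatorname{tr}\nabla^2\tilde w(y_B)+O\big(\ell'^{-2}L^{-1}\|K\|\big)\,.
\]
All but $L$ of the blocks can be grouped into adjacent pairs of opposite orientation. So the last sum is at most $CL^2\ell\,\ell'^{-5}+CL\ell'^{-4}\le CL\ell'^{-4}$. Therefore $|\sum_Bw\zeta_B|_{j+1}\le CL^{-1}\|K\|$, and the linear terms are part of the error.

\step{2}{Quadratic terms} Choose real functions $\rho_B^1,\rho_B^2$ supported in $B$, with zero sum, $\|\rho_B^a\|_1\le C$, and $\la\rho_B^a,\psi_v\ra=v_a$. For a neutral source write $\la\zeta,\psi_v\ra=\mathsf d\cdot v$, so that $|\mathsf d|\le C|\z|$. Then $\zeta-\sum_a\mathsf d_a\rho_B^a$ annihilates affine functions. By \eqref{est:multipole} and Lemma~\ref{lem:cauchy},
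\[
\Big\|\la w\zeta,\psi\ra^2-\Big(\sum_a\mathsf d_a\la w\rho_B^a,\psi\ra\Big)^2\Big\|_{j+1}^+\le C|\z|^2L^{-3}\,.
\]
The matrix $\int G\,\mathsf d\otimes\mathsf d\,d\nu_B$ is the Hessian at $0$ of $v\mapsto\S F_B^0(\psi_v)$. By symmetry it equals $\s_j(K)$ times the identity, for every block and both labels. So the claim holds with
\[
\mathcal U_{j+1}(B'):=\frac12\sum_{B\subset B'}\sum_{a=1}^2\la w\rho_B^a,\psi\ra^2\,.
\]
Each summand has norm at most $CL^{-2}$. On the field $v\cdot e/\ell'$ this activity equals $\frac12|v|^2$, and smoothing only adds a constant to it. Hence $\s_{j+1}(\mathcal U_{j+1})=1$.
\end{proof}

We define $K_{j+1}:=K_j'$, and we denote by $t_{j+1}$ the corresponding number \eqref{def:t}.

\begin{proposition}\label{prop:tuning}
There are $\delta=C_L\beta^{-1/2}$ and $s\in[-16\delta,16\delta]$, independent of $N$, such that
\[
\|K_j\|^+\le C\delta_j\,,\qquad\delta_j:=2^{1-j}\delta\,,\qquad1\le j\le N\,.
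\]
\end{proposition}
\begin{proof}
Write $\s_j:=\s_j(K_j)$. This number and $t_{j+1}$ involve only a planar neighborhood of one block, so they do not depend on $N>j$. By Proposition~\ref{prop:bulk}, as long as $\|K_j\|\le c_L$,
\begin{equation}\label{est:flow}
\|K_{j+1}\|^+\le C_1|\s_j|+C_1L^{-1}\|K_j\|\,,\qquad|\s_{j+1}-\s_j|\le C_1L^{-1}\|K_j\|\,.
\end{equation}
By Proposition~\ref{prop:first} we can choose $C_1\ge1$ and $\delta$ so that, in addition, $|\s_1+s/8|\le\delta$ and $\|K_1\|^+\le17C_1\delta$ for $|s|\le16\delta$. We take $L\ge68C_1^2$.

Wherever the norms stay small, the activities are continuous in $s$ for each $\psi$. This follows by induction and dominated convergence from the last bound in \eqref{est:basic} and the strict inequality in \eqref{est:C}. The functions $v\mapsto\S F_B^0(\psi_v)$ have uniformly bounded third derivatives near $0$. So $\s_j$ is continuous in $s$ as well.

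We construct nested compact intervals $I_j$ that $\s_j$ maps onto $[-\delta_j,\delta_j]$ and on which $\|K_j\|^+\le17C_1\delta_j$. The interval $I_1$ exists by the intermediate value theorem. On $I_j$, \eqref{est:flow} gives
\[
\|K_{j+1}\|^+\le(C_1+\tfrac14)\delta_j\le17C_1\delta_{j+1}\,,\qquad|\s_{j+1}-\s_j|\le\tfrac14\delta_j\,.
\]
So $\s_{j+1}$ takes values above $\delta_{j+1}$ and below $-\delta_{j+1}$ on $I_j$, and $I_{j+1}$ exists. Any $s\in\bigcap_jI_j$ has the required property.
\end{proof}

From now on $s$ has this value, and we set
\begin{equation}\label{def:eta}
\eta:=\frac1{4\sqrt3\,\pi b}\,.
\end{equation}
At scale $N$ the torus has $1800$ blocks, and the empty set carries two labels. So \eqref{est:basic} gives
\begin{equation}\label{eq:last}
\E\ZZ_N(K_N)=2+o(1)\qquad\text{as }N\to\infty\,.
\end{equation}

\section{Phases}\label{sec:phases}

\begin{proposition}\label{prop:phases}
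There is an ergodic Gibbs measure $\mu^+$ such that, if $\mu^-$ is its image under $u\mapsto\bar u$, every translation-invariant Gibbs measure is a convex combination of $\mu^+$ and $\mu^-$. Moreover, $\mu_N\to\mu:=\frac12(\mu^++\mu^-)$.
\end{proposition}

That $\mu^+\ne\mu^-$ will be shown in Section~\ref{sec:corr}. The proof of Proposition~\ref{prop:phases} uses the classical relation between uniqueness and differentiability of the pressure.

\begin{proof}
Let $\gamma$ be a finitely supported integer function on the edges of $\L$. Let $\gamma_x$ be its translate by $x$, and put $\Phi_x:=\cos\la\gamma_x,\omega\ra$. We show that $\nu(\Phi_0)$ is the same for all translation-invariant Gibbs measures $\nu$. In this proof $C_\gamma,c_\gamma$ may depend on $\gamma$, $L$, and $\beta$.

\step{1}{Lower bound} Let
\[
\mathcal G_N(\lambda):=\mu_N\Big(\prod_x(1+\lambda\Phi_x)\Big)\,,
\]
the product being over the sites of the torus. On a rhombus of side $M-C_\gamma$, the marginals of $\mu_N$ and $\nu$ have densities within a factor $e^{C_\gamma M}$ of each other. So, for real $|\lambda|\le\frac12$, Jensen's inequality gives
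\begin{equation}\label{est:jensen}
\liminf_{N\to\infty}M^{-2}\log\mathcal G_N(\lambda)\ge\lambda\nu(\Phi_0)-\lambda^2\,.
\end{equation}

\step{2}{The perturbed activities} We expand the product into insertions $\frac\lambda2e^{\pm\iota\la\gamma_x,\omega\ra}$ and apply \eqref{eq:poisson}, putting all of $\gamma_x$ on the upward triangles. Fix a finite connected union $S$ of triangles that contains all triangles meeting the support of $\gamma$. We repeat the proof of Proposition~\ref{prop:first}, declaring the triangles of $x+S$ active whenever there is an insertion at $x$.

On such a triangle we keep the whole factor $f(v+g)e^{v^2/2}$, with $v=\pm D\psi(T)$, together with its phase. Here $|g|\le C_\gamma$, so this factor has $[\,\cdot\,]\le C_\gamma$ by Lemma~\ref{lem:coherent}. Each insertion therefore costs at most $C_\gamma|\lambda|$ in the estimate. For complex $|\lambda|\le c_\gamma$ we obtain an activity $K_1(\lambda)$, polynomial in $\lambda$, such that
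\[
\mathcal G_N(\lambda)=\frac{\E\ZZ_1(K_1(\lambda))}{\E\ZZ_1(K_1)}\,,\qquad\|K_1(\lambda)-K_1\|\le C_\gamma|\lambda|\,.
\]
It is even, because the terms are invariant under the simultaneous change of sign of $\sigma$, $q$, $\psi$, and the insertions.

With the choice \eqref{def:t}, the map $K\mapsto K'$ is polynomial on even activities. By Proposition~\ref{prop:bulk} and Cauchy's estimate, it is $L_0$-Lipschitz on the ball $\|K\|\le c_L/2$, with $L_0=CL$. We may assume that $L_0^{3/2}\le L^2/2$. Put $\lambda_j:=c_\gamma L_0^{-j}$. By Proposition~\ref{prop:tuning}, for $|\lambda|\le\lambda_j$ the iterates $K_1(\lambda),\dots,K_j(\lambda)$ stay in this ball. The numbers $t_j^\pm(\lambda)$ subtracted on upward and downward $j$-blocks are holomorphic there, independent of large $N$, and bounded by $\frac12$. We set
\[
\mathsf f_j(\lambda):=\ell_j^{-2}\sum_\pm\log\frac{1-t_j}{1-t_j^\pm(\lambda)}\,,
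\]
so that $\mathsf f_j(0)=0$ and $|\mathsf f_j|\le C\ell_j^{-2}$ for $|\lambda|\le\lambda_j$.

\step{3}{Upper bound} Let $\lambda\ne0$ be real and small, and let $J$ be the largest integer with $|\lambda|\le\lambda_J/2$. By \eqref{est:basic}, $|\E\ZZ_J(K_J(\lambda))|\le3^{2M^2/\ell_J^2}$. We apply \eqref{eq:step} up to scale $J$ in the numerator of $\mathcal G_N$, and up to scale $N$ in the denominator. With \eqref{eq:last} we obtain
\[
\limsup_{N\to\infty}M^{-2}\log\mathcal G_N(\lambda)\le\sum_{j=2}^J\operatorname{Re}\mathsf f_j(\lambda)+C\ell_J^{-2}\,.
\]
By Cauchy's estimates, $C\ell_j^{-2}(|\lambda|/\lambda_j)^{3/2}$ bounds $|\mathsf f_j(\lambda)-\lambda\mathsf f_j'(0)|$ for $j\le J$, and it bounds $|\lambda\mathsf f_j'(0)|$ for $j>J$. Moreover, $\sum_j\ell_j^{-2}\lambda_j^{-3/2}<\infty$ and $\ell_J^{-2}\le C_\gamma|\lambda|^{3/2}$. So the right-hand side is at most
\[
\lambda\sum_{j\ge2}\operatorname{Re}\mathsf f_j'(0)+C_\gamma|\lambda|^{3/2}\,.
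\]
Comparing with \eqref{est:jensen} for both signs of $\lambda$, we find $\nu(\Phi_0)=\sum_j\operatorname{Re}\mathsf f_j'(0)$, which does not depend on $\nu$.

\step{4}{Conclusion} Let $\bar\nu$ be the image of $\nu$ under $u\mapsto\bar u$. Gibbs measures are rotation invariant, so the numbers $\nu(\Phi_0)$ determine all Fourier coefficients of $\frac12(\nu+\bar\nu)$. Hence $\mu:=\frac12(\nu+\bar\nu)$ does not depend on $\nu$. Every limit point of $(\mu_N)$ satisfies $\nu=\bar\nu$, so $\mu_N\to\mu$.

Let $\mu^+$ be any ergodic Gibbs measure. Then every $\nu$ satisfies $\nu\le2\mu=\mu^++\mu^-$. Its density with respect to $\mu$ is translation invariant, so $\nu$ is a convex combination of $\mu^+$ and $\mu^-$.
\end{proof}

\section{Correlations}\label{sec:corr}

For an observable $\O$ we define $K_j^\O$ by iterating \eqref{def:step} from $K_1^\O$, always with the numbers $t_j$ of the unperturbed flow. Then
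\begin{equation}\label{eq:ratio}
Z(\O)/Z(1)=\E\ZZ_N(K_N^\O)/\E\ZZ_N(K_N)\,.
\end{equation}
In this section $C'$ may depend on $L,n,n',\Lambda$, and we put $\kappa':=\log2/(3\log L)$.

\begin{proposition}\label{prop:corr}
Let $\O$ be as in Theorem~\ref{main}\,{\rm(iii)}, and let $J:=\lfloor\log_L\sqrt r\rfloor$. Let $B_i$ be the $J$-block containing $T_i$, and let $c_i(\sigma)$ be the value at $\psi=0$ of the neutral part of $K_J^\O(B_i,\sigma)$. If $r\ge C'$ and $N$ is large depending on $r$, then $|c_i-c_i^0|\le C_L\delta$ and
\[
\Big|\frac{Z(\O)}{Z(1)}-\frac12\sum_{\sigma=\pm1}\prod_ic_i(\sigma)\Big|\le C'r^{-\kappa'}\,.
\]
Moreover, $Z(e^{\iota\alpha})/Z(1)\to1$ as $N\to\infty$.
\end{proposition}

We first show that, locally, an observable acts only through a translation of the field.

\begin{lemma}\label{lem:local}
Let $R$ be a polygon embedded in the torus, and let $\O,\O'$ be observables that have the same factors at all marks meeting $R$. Let $H,H'$ be the associated fields. There is a function $\Xi$ with $D\Xi=H-H'$ in $R$ such that
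\[
K_j^\O(Y,\sigma,\psi)=K_j^{\O'}(Y,\sigma,\psi+\Xi)
\]
whenever $Y^*\subset R$ and both sides are defined.
\end{lemma}
\begin{proof}
The chain $\gamma-\gamma'$ has no boundary in $R$. So there are integers $m_T$ with $(\gamma-\gamma')_e=m_{T_e^+}+m_{T_e^-}$ on the interior edges of $R$. It follows that
\[
\gamma^T-\gamma'^T=o_T\,m|_T+m_T(1,1,1)\qquad\text{for }T\subset R\,,
\]
with integers $m_e$ on the edges of $R$. By \eqref{eq:split}, $\sum_{e\subset T}m_e\equiv0$ modulo $3$, so $m$ is a gradient modulo $3$ in $R$.

Put $\Xi:=\Theta-\Theta'+b^{-1/2}m$. Then $D\Xi=H-H'$. By \eqref{eq:cycle}, each term of \eqref{eq:Z} belonging to a polymer in $R$ is the corresponding term for $\O'$, evaluated at $\psi+\Xi$. Since $\Delta\Xi=0$ in the interior of $R$, the operators $w_j$ fix $\Xi$ near the polymers under consideration. So translation by $\Xi$ commutes with the first step and with \eqref{def:step}.
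\end{proof}

For a $j$-block $B$, we fix a triangular polygon $R_B\supset B^*$ contained in the $\ell_j/2$-neighborhood of $B$.

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
Let $j_1$ be the largest integer with $\ell_{j_1}\le r/\log^2r$, and let $j_2$ be the least integer with $\ell_{j_2}\ge r\log^2r$. We call $j$ \emph{regular} if $j\le j_1$ or $j\ge j_2$. For $\O=e^{\iota\alpha}$ every $j$ is called regular.

\step{1}{The field $H$} Testing $g$ against the range of $d$ and against constant fields, we find
\begin{equation}\label{eq:H}
H=b^{-1/2}\Big(d(d^*d)^{-1}\sum_{i\le n}\e_i1_{x_i}+H_0\Big)\,,
\end{equation}
where $H_0$ is constant and $|H_0|\le C'r/M^2$. The first and second differences of the Green function of the torus are bounded by $C(1+\dist)^{-1}$ and $C(1+\dist)^{-2}$. So $\|H\|_\infty\le1$. Moreover, if $j$ is regular and $B$ is a $j$-block disjoint from $\M_j$, then
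\begin{equation}\label{est:H}
|H|\le1/\ell_j\quad\text{in }R_B\,.
\end{equation}
Indeed, for $j\le j_1$ the nearest mark contributes at most $Cb^{-1/2}/\ell_j$, and the others at most $C'/r$. For $j\ge j_2$ we use $\sum\e_i=0$, which gives $|H|\le C'r/\ell_j^2$. For $\O=e^{\iota\alpha}$ the field $H$ is constant and $|H|\le Cb^{-1/2}/M$, so \eqref{est:H} holds as well.

\step{2}{Unmarked polymers} Let $y_j$ be the maximum of $\|K_j\|^+$ and of $\|K_j^\O\|_Y$ over the unmarked $Y$. If $j$ is regular and $B$ is an unmarked block, then Lemma~\ref{lem:local} with $\O'=1$ gives $K_j^\O(B,\sigma,\psi)=K_j(B,\sigma,\psi+\Xi)$. By \eqref{est:H}, $|e^{\la\zeta,\Xi\ra}|\le e^{\|k\|_1/\ell_j}$, and so $\|K_j^\O\|_B\le\|K_j\|^+$. For polymers with more than one block we use \eqref{est:linear}. Thus
\begin{equation}\label{est:unmarked}
y_{j+1}\le\max\{C\delta_{j+1},\,y_j/4\}\qquad\text{if $j+1$ is regular and $y_j\le c_L$}\,.
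\end{equation}
By \eqref{est:first}, $y_j\le C_L\delta_j$ for $j\le j_1$. For $\O=e^{\iota\alpha}$ this holds up to $j=N$, so the numerator in \eqref{eq:ratio} is $2+o(1)$. This proves the last claim of the proposition.

\step{3}{An isolated group of marks} Let $Y_j$ be a small component of $\M_j$, and suppose that the component $Y_{j+1}$ of $\M_{j+1}$ containing it has no further marks. Let $c^{(j)}(\sigma)$ be the value at $0$ of the neutral part of $K_j^\O(Y_j,\sigma)$. Let $\varrho_j$ be the maximum of $\|K_j^\O-c^{(j)}1_{Y=Y_j}\|_Y$ over the polymers $Y$ whose marks are exactly those of $Y_j$.

For a polymer $V$ at scale $j+1$ with these marks, every term of \eqref{def:step} has exactly one marked factor. By Lemma~\ref{lem:count}, the terms with a further factor contribute at most $C_L(|c^{(j)}|+\varrho_j)y_j$, and those consisting of one large polymer contribute at most $\varrho_j/L$. The remaining terms have $V=Y_{j+1}$, and their sum is $c^{(j)}+\S F$ with $A^{|V|-1}\|F\|_j\le C\varrho_j$. By Lemma~\ref{lem:taylor} with $l=1$, $\S F$ is a constant up to $C\varrho_j/L$ in $\|\cdot\|_V$. Hence, if $y_j\le c_L$,
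\begin{equation}\label{est:marked}
\begin{aligned}
\varrho_{j+1}&\le\tfrac14\varrho_j+C_L(|c^{(j)}|+\varrho_j)y_j\,,\\
|c^{(j+1)}-c^{(j)}|&\le C\varrho_j+C_L(|c^{(j)}|+\varrho_j)y_j\,.
\end{aligned}
\end{equation}

\step{4}{Small scales} For $j<j_1$, Step~3 applies to each mark separately. By \eqref{est:first} and induction,
\[
\varrho_j\le C_L\delta_j\,,\qquad|c^{(j+1)}-c^{(j)}|\le C_L\delta_j\,,\qquad|c^{(1)}-c_i^0|\le C_L\delta\,.
\]
In particular $|c_i-c_i^0|\le C_L\delta$.

A polymer $V$ with several marks at a scale $j\le j_1$ has at least $\log^2r/C'$ blocks. By \eqref{est:first}, Lemma~\ref{lem:count}, and induction on $j$, all marked activities have norm at most $3$, and those with several marks satisfy $\|K_j^\O\|_V\le C'2^{-|V|}\le1/r$. Therefore
\[
\|K_{j_1}^\O-P_{j_1}[c]\|\le C'2^{-J}\le C'r^{-3\kappa'/2}\,.
\]

\step{5}{Intermediate scales} The terms of \eqref{def:step} with $\mathcal W=\emptyset$ and all factors taken from $P_j[c]$ add up to $P_{j+1}[c]$. Indeed, a label that is constant on the boundary of each polymer extends continuously to $V$, and so it is constant. Every other term contains a factor $t_{j+1}$ or a factor $K_j^\O-P_j[c]$. By Lemma~\ref{lem:count}, as long as the deviations are at most $c_L$,
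\[
\|K_{j+1}^\O-P_{j+1}[c]\|\le C'\big(\|K_j^\O-P_j[c]\|+\delta_j\big)\,.
\]
Since $j_2-j_1\le C\log\log r$, we get
\[
\|K_{j_2}^\O-P_{j_2}[c]\|\le(\log r)^{C'}r^{-3\kappa'/2}\le r^{-\kappa'}\,.
\]

\step{6}{Large scales} For $j\ge j_2$ all marks lie in a disc of radius $\ell_j/5$, so $\M_j$ is a small polymer. We apply \eqref{est:unmarked} and \eqref{est:marked} to the group of all marks. They give
\[
y_j+\varrho_j\le C'r^{-\kappa'}2^{j_2-j}\,,\qquad\Big|c^{(N)}-\prod_ic_i\Big|\le C'r^{-\kappa'}\,.
\]
Finally, $\E\ZZ_N(K_N^\O)=c^{(N)}(+)+c^{(N)}(-)+o(1)$. The claim follows from \eqref{eq:last} and \eqref{eq:ratio}.
\end{proof}

It remains to show that the numbers $c_i$ do not depend on the position of the marks relative to the blocks.

\begin{proof}[Proof of Theorem~\ref{main}]
\step{1}{The amplitudes are local} Fix $r$ large and then $N$ large. Choose $y_0\in3\ell_J\L$ with $r\le|y_0|\le2r$. Let $\Psi(x)$ be the number $c_1(+)$ for the observable $u(x)\overline{u(x+y_0)}$, and let $\mathsf m(T)$ be the number $c_1(+)$ for $\chi(T)\chi(T+y_0)$. Both functions are $3\ell_J\L$-periodic, and they are within $C_L\delta$ of $e^{\iota\Q\cdot x}$ and $1$, respectively.

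The terms of \eqref{eq:Z} have two symmetries, which the iteration preserves. If $Y$ contains $n'_Y$ chirality marks, then
\[
K_j^{\bar\O}(Y,\sigma,-\psi)=\overline{K_j^\O(Y,\sigma,\psi)}\,,\qquad K_j^{\bar\O}(Y,-\sigma,-\psi)=(-1)^{n'_Y}K_j^\O(Y,\sigma,\psi)\,.
\]
Hence the number attached to a spin is conjugated when either $\sigma$ or $\O$ is reversed, while $\mathsf m(T)$ is real and changes sign with $\sigma$.

We compare a general observable with these two by Lemma~\ref{lem:local} in $R_{B_i}$. By \eqref{eq:H}, $|D\Xi|\le C'/r$ there. For neutral sources this gives $|e^{\la\zeta,\Xi\ra}-1|\le C'(\ell_J/r)\ww_J(\z)$. So, up to errors $C'r^{-1/2}$,
\[
c_i(\sigma)=\begin{cases}\Psi(x_i)&\text{if }i\le n,\ \sigma\e_i=1\,,\\ \overline{\Psi(x_i)}&\text{if }i\le n,\ \sigma\e_i=-1\,,\\ \sigma\,\mathsf m(T_i)&\text{if }i>n\,.\end{cases}
\]

\step{2}{The amplitudes are constant} In this step all statements hold up to errors $C'r^{-\kappa'}$. By Proposition~\ref{prop:dual}, the ratio $Z(\O)/Z(1)$ is invariant under translations of $\O$. Every class modulo $3\ell_J\L$ contains a vector of length between $r$ and $2r$. So Proposition~\ref{prop:corr} shows that, for every $y\in\L$,
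\[
\operatorname{Re}\big(\Psi(x+y)\overline{\Psi(x)}\big)\quad\text{does not depend on }x\,.
\]
Taking $y=0$, we see that $|\Psi|$ is constant.

Write $\Psi(x)=|\Psi(x)|e^{\iota\Q\cdot x+\iota\varphi(x)}$ with $|\varphi|\le C_L\delta$. If $\mathrm c(y)\ne0$, the cosine has nonzero derivative near $\Q\cdot y$. So $\varphi(x+y)-\varphi(x)$ does not depend on $x$. Its average over a period vanishes, and hence it vanishes. Every vector with $\mathrm c(y)=0$ is a sum of two vectors with $\mathrm c(y)\neq0$, so $\varphi$ is constant.

Similarly, $\mathsf m(T)^2=\mu_N(\chi(T)\chi(T+y_0))$. The right-hand side does not depend on $T$, by the translation and inversion symmetries of $\mu_N$. So $\mathsf m(T)$ is constant.

The constant phase $\varphi$ cancels in $\prod_ic_i$ because $\sum\e_i=0$. We conclude that there are numbers $\mathsf a_{r,N},\mathsf m_{r,N}=1+O(C_L\delta)$ such that
\begin{equation}\label{eq:almost}
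\frac{Z(\O)}{Z(1)}=\frac12\sum_\sigma\mathsf a_{r,N}^n(\sigma\mathsf m_{r,N})^{n'}e^{\iota\sigma\Q\cdot\sum\e_ix_i}+O(r^{-\kappa'})\,.
\end{equation}

\step{3}{Proof of {\rm(iii)} and {\rm(iv)}} Let $\mathcal R(y)$ be the effective resistance between $0$ and $y$ in $\L$. By \cite[Theorem~4.4.4]{LL},
\[
\mathcal R(y)=\frac1{\sqrt3\,\pi}\log|y|+\mathcal R_0+O(|y|^{-2})
\]
for a constant $\mathcal R_0$. By \eqref{eq:H}, $\|H\|^2\to-\frac1{2b}\sum_{i<i'}\e_i\e_{i'}\mathcal R(x_i-x_{i'})$ as $N\to\infty$. Since $\sum_{i<i'}\e_i\e_{i'}=-n/2$, we obtain from \eqref{def:eta}
\[
\lim_{N\to\infty}e^{-\|H\|^2/2}=e^{-n\mathcal R_0/(8b)}\prod_{i<i'}|x_i-x_{i'}|^{\eta\e_i\e_{i'}}\big(1+O(r^{-2})\big)\,.
\]
Let $(\mathsf a_r,\mathsf m_r)$ be a limit point of $(\mathsf a_{r,N},\mathsf m_{r,N})$ as $N\to\infty$. For $r\le r'\le2r$, we apply \eqref{eq:almost} to the same two-point functions with both parameters. This gives $|\mathsf a_r-\mathsf a_{r'}|+|\mathsf m_r-\mathsf m_{r'}|\le C'r^{-\kappa'}$. So these numbers converge, at the rate $r^{-\kappa'}$, to limits $\mathsf a_\infty$ and $\mathsf m$.

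Now (iii) follows, with the exponent $\kappa'$ and $\mathsf a:=\mathsf a_\infty e^{-\mathcal R_0/(8b)}$. The bounds on $\mathsf m$, $\mathsf a$, $\eta$ follow from $|s|\le16\delta$ and $\delta=C_L\beta^{-1/2}$.

For $\O=e^{\iota\alpha}$, $H$ is the projection of $g$ onto the constant fields. A constant field $v\in\Pi$ has $\la g,v\ra=b^{-1/2}Mv_1$ and $\|v\|^2=2M^2|v|^2$. So $\|H\|^2=1/(3b)$. By Proposition~\ref{prop:corr}, $\mu_N(e^{\iota\alpha})\to e^{-1/(6b)}$, which is (iv).

\step{4}{Proof of {\rm(i)} and {\rm(ii)}} Every triangle has one edge in each direction, so $\mu^+(\chi(T))$ does not depend on $T$. Let $\bar\chi_r$ be the average of $\chi$ over a lattice rhombus of side $\lfloor r\rfloor$. By the ergodic theorem it converges in $L^2(\mu)$ to a function $\bar\chi$ that equals $\pm\mu^+(\chi(T))$ almost surely under $\mu^\pm$.

By (iii), $\mu(\bar\chi_r^2)=\mathsf m^2+O(r^{-\kappa'})$. Hence $|\mu^+(\chi(T))|=\mathsf m>0$, and after exchanging the names of $\mu^\pm$ if necessary, (i) follows from Proposition~\ref{prop:phases}. Moreover,
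\[
\mu^\pm=(1\pm\bar\chi/\mathsf m)\,\mu\,,\qquad\mu\big((\bar\chi_r-\bar\chi)^2\big)=\mu(\bar\chi_r^2)-\mathsf m^2=O(r^{-\kappa'})\,.
\]
Let $r=|x-y|$, and place the rhombus at a distance of order $r$ from $x$ and $y$. We apply (iii) with $n=2$ and $n'=0,1$, and we obtain
\begin{align*}
\mu^\pm\big(u(x)\overline{u(y)}\big)&=\mu\big(u(x)\overline{u(y)}\,(1\pm\bar\chi_r/\mathsf m)\big)+O(r^{-\kappa'/2})\\
&=r^{-\eta}\big(\mathsf a^2e^{\pm\iota\Q\cdot(x-y)}+O(r^{-\kappa'})\big)+O(r^{-\kappa'/2})\,.
\end{align*}
For $\beta$ large we have $\eta\le\kappa'/4$. This proves (ii) and completes the proof, with $\kappa:=\kappa'/4$.
\end{proof}

\end{document}
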